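\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\Md}{\operatorname{Mod}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\emphbf}[1]{\emph{\textbf{#1}}}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
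\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\title{Perforation in $K_0$ of Simple Unit-Regular Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which orderings can occur in $K_0$ of a von Neumann regular ring. We prove that every partially ordered abelian group with order-unit is an ordered subgroup of $K_0$ of a unit-regular ring, and that the ring can be chosen simple if the group is countable and simple. As a consequence we obtain a simple unit-regular ring with a unique rank function whose $K_0$ is not strictly unperforated. This gives a negative answer to the comparability problem for simple regular rings.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
A ring $R$ is (von Neumann) regular if for each $x\in R$ there is $y\in R$ with $xyx=x$, and unit-regular if $y$ can always be chosen invertible. Such rings originate in von Neumann's continuous geometries, where a real-valued rank function decides whether one principal right ideal embeds in another. Much of the later theory asks how far this picture extends, see \cite{Goo91,Goo95b}. If $R$ is unit-regular, then its finitely generated projective modules are classified by the positive cone of $K_0(R)$, so this becomes a question about a partially ordered group. The basic case is the following \emph{comparability problem}:
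\begin{quote}
Let $R$ be a simple unit-regular ring. Is $K_0(R)$ strictly unperforated, that is, does $ng>0$ with $n\geq 1$ imply $g>0$?
\end{quote}
A positive answer would mean that $xR$ embeds in $yR$ whenever $\rho(x)<\rho(y)$ for all rank functions $\rho$ on $R$. For these rings strict unperforation is equivalent to the weak comparability condition of O'Meara \cite{OM91}, see \cite{AGPT95} and \cite[Section 3]{OPR11}.

To our knowledge the problem has remained open. The closest result is due to Goodearl \cite{Goo95a}, who embedded every countable torsion abelian group in $K_0$ of a simple unit-regular ring, but also proved that his examples are strictly unperforated. The formal properties of $K_0$ give no obstruction, since there are simple interpolation groups which are not strictly unperforated, see \cite{Par98,Weh98a}. For simple $C^*$-algebras such perforation was found by Villadsen \cite{Vil98}, by a topological method. The problem is also a test case for the realization problem, which asks whether each countable conical refinement monoid is the monoid of finitely generated projective modules over a regular ring. See \cite{Ara09} for a survey, \cite{ABP20} for the finitely generated case, and \cite{ABCPV26} for recent work.

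In this paper we solve the comparability problem with a construction from the theory of functor categories. Kvamme \cite{Kva22} builds an abelian category around an additive category $\cX$ as the Serre quotient of the category $\md\cX$ of finitely presented functors by the effaceable functors, and he controls it through its universal property. We apply this to a category $\cX$ of systems of linear equations in one unknown subobject, and we adapt the Serre subcategory so that the unknown becomes a complement of a given subobject. Iterating gives an abelian category in which all exact sequences split, and hence a regular ring. The main point is that the construction creates no new inequalities in $K_0$. We use the following terminology to state the result.

\begin{Definition}\label{Ordered groups}
An \emphbf{ordered group} is a partially ordered abelian group $G$ with a distinguished order-unit $u\neq 0$. Here $x\in G^+$ is an order-unit if each $g\in G$ satisfies $g\leq Nx$ for some $N\geq 1$.
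\begin{enumerate}
\item $G$ is \emphbf{simple} if each non-zero element of $G^+$ is an order-unit;
\item An \emphbf{embedding} $\iota\colon G\to G'$ is a homomorphism preserving $u$ such that $\iota(g)\geq 0$ if and only if $g\geq 0$;
\item A \emphbf{state} is a homomorphism $s\colon G\to \bR$ with $s(G^+)\subseteq \bR_{\geq 0}$ and $s(u)=1$;
\item $G$ has \emphbf{radius at most} $r$, where $r\in \bR_{\geq 0}$, if it has a state $s$ such that $s(g)>r$ implies $g\geq 0$.
\end{enumerate}
\end{Definition}

Embeddings are injective, and we treat them as inclusions. The distinguished order-unit of $K_0(R)$ is $[R]$.

\begin{Theorem}\label{Main theorem}
Let $k$ be a field and let $G$ be an ordered group. The following hold:
\begin{enumerate}
\item\label{Main:1} There are a unit-regular $k$-algebra $R$ and an embedding $G\to K_0(R)$;
\item\label{Main:2} If $k$ is finite and $G$ is countable and simple, then $R$ can be chosen countable and simple;
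\item\label{Main:3} If $k$ is countable and $G$ is countable, simple and of radius at most $r$ for some $r$, then $R$ can be chosen countable and simple, with a unique rank function.
\end{enumerate}
\end{Theorem}

If $R$ is simple and unit-regular, then every ordered group embedded in $K_0(R)$ is simple. Hence part \eqref{Main:2} determines exactly which countable ordered groups embed in $K_0$ of such a ring. Applying part \eqref{Main:3} to an ordering of $\bZ$ answers the comparability problem.

\begin{Corollary}\label{Main corollary}
Let $k$ be a countable field, and let $2\leq a<b$ be coprime integers. There are a countable simple unit-regular $k$-algebra $R$ with a unique rank function $\rho$, and an idempotent $e\in R$, such that the following hold:
\begin{enumerate}
\item\label{Cor:1} $(eR)^b\cong ((1-e)R)^a$, so that $\rho(e)=a/(a+b)<\rho(1-e)$;
\item\label{Cor:2} $(eR)^j$ does not embed in $((1-e)R)^j$ for $1\leq j<a$;
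\item\label{Cor:3} $K_0(R)$ is not strictly unperforated, and $R$ does not satisfy weak comparability.
\end{enumerate}
\end{Corollary}

Taking $a=2$ and $b$ large, we see that an idempotent can have arbitrarily small rank without being subequivalent to its complement. We also obtain a unit-regular ring with a non-free projective module whose square is free, see Corollary \ref{Free square}. We do not settle the realization problem or the separativity problem for regular rings, see Remark \ref{Limits}.

All our rings come from an abelian category $\cA$ with a function $\mu$ from its objects to the positive cone of an ordered group $G$. We collect here the conditions on $\mu$ which occur:
\begin{enumerate}
\item[(M1)] $\mu(A)=\mu(A')+\mu(A'')$ for each exact sequence $0\to A'\to A\to A''\to 0$;
\item[(M2)] $\mu(A)=0$ only if $A\cong 0$;
\item[(C1)] If $K_1,K_2\subseteq B$ are subobjects with $\mu(K_1)=\mu(K_2)$, then they have a common complement, i.e.\ $B=K_1\oplus D=K_2\oplus D$ for some $D\subseteq B$;
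\item[(C2)] Each element of $G^+$ is a value of $\mu$.
\end{enumerate}

\subsection{Conventions}
We fix a field $k$. Categories and functors are $k$-linear, and essentially small categories are tacitly replaced by skeletons. A category is countable if it has countably many morphisms. For an object $B$ and a finite-dimensional vector space $E$ we write $B\otimes E$ for the tensor product over $k$, which is isomorphic to $B^{\dim E}$. Modules are right modules. If $C$ is a submonoid of an abelian group $\Pi$, then $\Pi_C$ denotes the group $\Pi/(C\cap -C)$, partially ordered by the image of $C$. An element of $\Pi$ becomes $\geq 0$ in $\Pi_C$ if and only if it lies in $C$.

\subsection{Acknowledgement}
Several ideas are borrowed. The use of quotients of $\md\cX$ follows \cite{Kva22}, and goes back to Auslander \cite{Aus66} and Freyd \cite{Fre66}. Adjoining splittings and isomorphisms universally is the method of Bergman \cite{Ber74}, and extending rank functions along free constructions is that of Schofield \cite{Sch85}. Additive functions on functor categories were studied by Crawley-Boevey \cite{CB94}. The function $\delta$ in Section \ref{Section adjoining} is modelled on the formula for noncommutative rank \cite{FR04}, and the fixed point used there is an elementary case of the Knaster--Tarski theorem \cite{Tar55}.

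\section{Finitely presented functors}
In this section we collect the standard facts we need on functor categories and Serre quotients. Let $\cX$ be a small abelian category. We write $h_P=\cX(-,P)$, and we let $\md\cX$ be the category of functors which are cokernels of morphisms $h_{P_1}\to h_{P_0}$. It is abelian \cite{Aus66,Fre66}, its projective objects are the representable functors, and $P\mapsto h_P$ is left exact and fully faithful. Putting $P_2=\Ker(P_1\to P_0)$, we see that each $F\in\md\cX$ has a projective resolution
\begin{equation}\label{Resolution}
0\to h_{P_2}\to h_{P_1}\to h_{P_0}\to F\to 0.
\end{equation}
The second part of the next lemma is the case we need of the universal property used in \cite[Section 4]{Kva22}.

\begin{Lemma}\label{Functor facts}
The following hold:
\begin{enumerate}
\item\label{Functor:1} If $[h_P]=[h_{P'}]$ in $K_0(\md\cX)$, then $P\oplus Q\cong P'\oplus Q$ for some $Q\in\cX$;
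\item\label{Functor:2} A left exact functor from $\cX$ to an abelian category $\cB$ extends to an exact functor $\md\cX\to\cB$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since all objects of $\md\cX$ have finite projective dimension, $K_0(\md\cX)$ is the Grothendieck group of the projective objects under direct sum. This gives \eqref{Functor:1}. In \eqref{Functor:2}, the right exact extension of the functor keeps \eqref{Resolution} exact. Hence its higher left derived functors vanish.
\end{proof}

If $\cS$ is a Serre subcategory of a small abelian category $\cB$, then $\cB/\cS$ is abelian, and the quotient functor is exact and kills precisely the objects of $\cS$. Up to isomorphism each short exact sequence in $\cB/\cS$ comes from one in $\cB$, see \cite[Chapter III]{Gab62}.

\begin{Lemma}\label{Vector space model}
If $F\in \cB$ is not in $\cS$, then there is an exact functor $M\colon\cB\to\Md k$ which vanishes on $\cS$ and satisfies $M(F)\neq 0$.
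\end{Lemma}

\begin{proof}
By \cite[Chapter II]{Gab62} the category $\cB/\cS$ has a full exact embedding into a Grothendieck category. If $I$ is an injective cogenerator of the latter, then $M=\Hom_k(\Hom(-,I),k)$ has the required properties.
\end{proof}

\section{Measured categories}
In this section we translate the construction of unit-regular rings into a problem about abelian categories.

\begin{Definition}
Let $\cA$ be a small abelian category and $G$ an ordered group. A function $\mu$ from the objects of $\cA$ to $G^+$ is \emphbf{additive} if it satisfies (M1). If it also satisfies (M2), then $(\cA,G,\mu)$ is a \emphbf{measured category}. An \emphbf{extension} of it is a measured category $(\cA',G',\mu')$ together with an embedding $G\subseteq G'$ and an exact functor $\Phi\colon\cA\to\cA'$ such that $\mu'\circ\Phi=\mu$.
\end{Definition}

By (M2) the functor $\Phi$ is faithful. We usually omit it from the notation and write $\mu$ for $\mu'$. The opposite of a measured category is measured. We will use three further constructions.

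\emph{Quotients.} If $\nu$ is an additive function on $\cB$, then the objects on which it vanishes form a Serre subcategory $\Ker\nu$, and $\nu$ makes $\cB/\Ker\nu$ a measured category.

\emph{Limits.} A chain of extensions has a direct limit, formed separately for the categories and for the ordered groups. It is an extension of each member of the chain. A pair of subobjects of equal measure in the limit comes from such a pair in some member, since the functors are exact and faithful and the maps of groups are injective.

\emph{Adding a value.} Let $0\neq g\in G^+$. Then $\cA\times\md k$ with the function $(A,E)\mapsto \mu(A)+(\dim E)g$ is an extension, with the same group $G$, in which $g$ is a value.

\begin{Proposition}\label{From categories to rings}
Let $(\cA,G,\mu)$ be a measured category satisfying \textup{(C1)} and \textup{(C2)}. Choose $U\in\cA$ with $\mu(U)=u$, and put $R=\End_{\cA}(U)$. The following hold:
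\begin{enumerate}
\item $R$ is a unit-regular $k$-algebra and $K_0(R)\cong G$ as ordered groups;
\item If $G$ is simple, then $R$ is simple;
\item If $G$ is simple and has a unique state, then $R$ has a unique rank function.
\end{enumerate}
\end{Proposition}

\begin{proof}
Condition (C1) with $K_1=K_2$ shows that all subobjects are direct summands. Applying this to kernels and images shows that $R$ is regular. If $\mu(A)=\mu(A')$, then $A$ and $A'$ have a common complement in $A\oplus A'$, so $A\cong A'$. Together with (C2), this shows that $\mu$ identifies the monoid of isomorphism classes of $\cA$ with $G^+$. As $u$ is an order-unit, each object is a summand of some $U^n$. Hence $\cA(U,-)$ is an equivalence from $\cA$ to the category of finitely generated projective $R$-modules. These modules therefore cancel from direct sums, so $R$ is unit-regular by \cite[Theorem 4.5]{Goo91}. Also $K_0(R)\cong G$, since $G=G^+-G^+$.

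Assume $G$ is simple, and let $0\neq x\in R$. Then $R$ is a summand of $(xR)^n$ for some $n$, so $RxR=R$. Finally, the pseudo-rank functions on a regular ring correspond bijectively to the states on its $K_0$ by \cite[Proposition 17.12]{Goo91}, and on a simple ring they are all rank functions.
\end{proof}

\section{Adjoining a subobject}\label{Section adjoining}
In this section we adjoin to a measured category a subobject of prescribed measure. Fix a measured category $(\cA,G,\mu)$, an object $B\in\cA$, and an element $t\in G$ with $0\leq t\leq\mu(B)$.

Let $\cX=\cX(B)$ be the category of triples
\[
P=(Y,E,y),
\]
where $Y\in\cA$, where $E$ is a finite-dimensional vector space, and where $y\colon Y\to B\otimes E$ is a morphism. A morphism $(Y,E,y)\to(Y',E',y')$ consists of morphisms $f\colon Y\to Y'$ and $\alpha\colon E\to E'$ with $y'f=(1\otimes\alpha)y$. Since $B\otimes-$ is exact, $\cX$ is abelian, and kernels and cokernels are computed componentwise. We regard $\cA$ as a subcategory of $\cX$ through the exact functor $A\mapsto(A,0,0)$. We put
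\[
\Gamma=(B,k,1_B),
\]
and we let $\gamma\colon\Gamma\to B$ be the morphism $(1_B,0)$. One should think of $\Gamma$ as an unknown subobject of $B$, and of $P$ as the preimage of $\Gamma\otimes E$ under $y$. Indeed, $P$ is the pullback in $\cX$ of
\begin{equation}\label{Pullback}
Y\xrightarrow{y}B\otimes E\xleftarrow{\gamma\otimes 1}\Gamma\otimes E.
\end{equation}

For a subspace $e\subseteq E$ we define
\[
P(e)=y^{-1}(B\otimes e)\subseteq Y\quad\text{and}\quad \delta(P,e)=\mu(P(e))-(\dim e)t\in G.
\]
We call $P$ \emphbf{determined} if the set of all $\delta(P,e)$ has a greatest element, which we then denote by $d(P)$. For example, the objects $A\in\cA$, the object $\Gamma$, and the objects $(0,E,0)$ are determined, and
\begin{equation}\label{Basic values}
d(A)=\mu(A),\qquad d(\Gamma)=\mu(B)-t,\qquad d(0,E,0)=0.
\end{equation}
In general the set of all $\delta(P,e)$ need not even have a supremum. The aim of this section is the following result.

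\begin{Theorem}\label{Extension theorem}
There are an embedding $G\subseteq G'$ and an additive function $\nu$ on $\md\cX$ with values in $G'^+$ such that $\nu(h_P)=d(P)$ for all determined $P$. The functor $A\mapsto h_A$ makes $(\md\cX/\Ker\nu,G',\nu)$ an extension of $(\cA,G,\mu)$.
\end{Theorem}

We start with the formal properties of $\delta$.

\begin{Lemma}\label{Subadditivity}
The following hold:
\begin{enumerate}
\item\label{Sub:1} Let $0\to P'\to P\to P''$ be exact in $\cX$, with underlying vector spaces $E'\subseteq E$ and $E''$. Let $e\subseteq E$ be a subspace, put $e'=e\cap E'$, and let $e''$ be the image of $e$ in $E''$. Then
\[
\delta(P,e)\leq\delta(P',e')+\delta(P'',e'');
\]
\item\label{Sub:2} $\delta(P'\oplus P'',e'\oplus e'')=\delta(P',e')+\delta(P'',e'')$ for all objects $P',P''$ and all subspaces $e',e''$;
\item\label{Sub:3} If $P'$ and $P''$ are determined, then so is $P'\oplus P''$, and $d(P'\oplus P'')=d(P')+d(P'')$.
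\end{enumerate}
\end{Lemma}

\begin{proof}
In \eqref{Sub:1} we have $(B\otimes e)\cap(B\otimes E')=B\otimes e'$, so there is an exact sequence $0\to P'(e')\to P(e)\to P''(e'')$ in $\cA$. The inequality follows since $\dim e=\dim e'+\dim e''$. Part \eqref{Sub:2} is clear. Part \eqref{Sub:3} follows from \eqref{Sub:2} and from \eqref{Sub:1} applied to a split exact sequence.
\end{proof}

The next lemma is the central step. It replaces the choice of an optimal subspace, which is impossible in a partially ordered group, by the choice of a fixed point.

\begin{Lemma}\label{Fixed point lemma}
Let $U,W\in\cX$ be determined, and assume $[F]+[h_U]=[h_W]$ in $K_0(\md\cX)$ for some $F\in\md\cX$. Then $d(U)\leq d(W)$.
\end{Lemma}

\begin{proof}
Choose a resolution \eqref{Resolution} of $F$. By Lemma \ref{Functor facts} \eqref{Functor:1} the objects $P_2\oplus P_0\oplus U$ and $P_1\oplus W$ become isomorphic after adding some $Q\in\cX$. Adding the identity of $Q$ to $P_1\to P_0$ changes neither $F$ nor $P_2$. So we may assume that there is an isomorphism
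\[
\sigma\colon P_2\oplus P_0\oplus U\xrightarrow{\cong}P_1\oplus W.
\]
Let $E_i$, $E_U$ and $E_W$ be the vector spaces underlying $P_i$, $U$ and $W$, and choose $e_U\subseteq E_U$ with $\delta(U,e_U)=d(U)$. For a subspace $e\subseteq E_1$, let $e_2=e\cap E_2$, let $e_0$ be the image of $e$ in $E_0$, and put
\[
\tilde e=\sigma(e_2\oplus e_0\oplus e_U)\subseteq E_1\oplus E_W\quad\text{and}\quad \Theta(e)=\tilde e\cap E_1.
\]
The map $\Theta$ preserves inclusions. Hence $0\subseteq\Theta(0)\subseteq\Theta^2(0)\subseteq\cdots$, and since $E_1$ is finite-dimensional there is a subspace $e$ with $\Theta(e)=e$. For this subspace we have
\begin{align*}
\delta(P_1,e)+d(U)&\leq\delta(P_2,e_2)+\delta(P_0,e_0)+\delta(U,e_U)\\
&=\delta(P_1\oplus W,\tilde e)\\
&\leq\delta(P_1,\Theta(e))+d(W).
\end{align*}
The two inequalities are Lemma \ref{Subadditivity} \eqref{Sub:1} for the sequences $0\to P_2\to P_1\to P_0$ and $0\to P_1\to P_1\oplus W\to W$. The equality holds by Lemma \ref{Subadditivity} \eqref{Sub:2} and since $\sigma$ is an isomorphism. Subtracting $\delta(P_1,e)=\delta(P_1,\Theta(e))$ gives the result.
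\end{proof}

\begin{proof}[Proof of Theorem \ref{Extension theorem}]
Let $\Pi$ be the quotient of $G\oplus K_0(\md\cX)$ by the subgroup generated by the elements $(d(P),-[h_P])$ with $P$ determined. Let $C\subseteq \Pi$ be the submonoid consisting of the classes of $(g_0,[F])$ with $g_0\in G^+$ and $F\in\md\cX$. Put $G'=\Pi_C$, and let $\nu(F)$ be the class of $(0,[F])$. Then $\nu$ is additive, and $\nu(h_P)=d(P)$ if $P$ is determined.

Assume $g\in G$ becomes $\geq 0$ in $G'$. By Lemma \ref{Subadditivity} \eqref{Sub:3} we can write
\[
(g,0)=(g_0,[F])+(d(W),-[h_W])-(d(U),-[h_U])
\]
with $g_0\in G^+$ and with $U$ and $W$ determined. The second coordinate gives $[F]+[h_U]=[h_W]$. By Lemma \ref{Fixed point lemma} the first coordinate then gives $g\geq 0$ in $G$.

The morphism $P=(Y,E,y)\to Y$ has kernel $(0,E,0)$, so $\nu(h_P)\leq\mu(Y)$ by \eqref{Basic values}. Hence each $\nu(F)$ lies between $0$ and an element of $G$. It follows that $u$ is an order-unit of $G'$, and so $G\to G'$ is an embedding.

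Finally, let $0\to A'\to A\to A''\to0$ be exact in $\cA$. Then $0\to h_{A'}\to h_A\to h_{A''}$ is exact, and the value of $\nu$ on the cokernel of the last map is $\mu(A'')-\mu(A)+\mu(A')=0$. Therefore $\cA\to\md\cX/\Ker\nu$ is exact.
\end{proof}

\section{Embeddings into unit-regular rings}\label{Section complements}
In this section we prove Theorem \ref{Main theorem} \eqref{Main:1}. It is a consequence of the following result.

\begin{Theorem}\label{Completion}
Each measured category has an extension satisfying \textup{(C1)} and \textup{(C2)}.
\end{Theorem}

We first treat one instance of (C1), in a form which will also be used later. Let $(\cA,G,\mu)$ be a measured category, and let $K_1,K_2\subseteq B$ be subobjects with $\mu(K_1)=\mu(K_2)=t$. Put $\cX=\cX(B)$. For $i=1,2$ let $T_i\in\cX$ be the triple $(K_i,k,\text{inclusion})$. The morphism $\gamma$ induces exact sequences
\begin{equation}\label{T sequence}
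0\to T_i\to\Gamma\to B/K_i\to 0
\end{equation}
in $\cX$. Let $\cN$ be the Serre subcategory of $\md\cX$ generated by the following functors:
\begin{enumerate}
\item[(N1)] $\Coker(h_A\to h_{A''})$ for all epimorphisms $A\to A''$ in $\cA$;
\item[(N2)] $\Coker(h_\Gamma\to h_{B/K_i})$ for $i=1,2$;
\item[(N3)] $h_{T_i}$ for $i=1,2$.
\end{enumerate}
The functors in (N1) and (N2) are effaceable in the sense of \cite{Kva22}. It is essential not to include all effaceable functors, since the quotient by these is just $\cX$.

\begin{Definition}
An additive function $\nu$ on $\md\cX$ is \emphbf{admissible} if it takes values in an ordered group in which $G$ is embedded, vanishes on $\cN$, and satisfies $\nu(h_A)=\mu(A)$ for all $A\in\cA$.
\end{Definition}

\begin{Lemma}\label{Admissible functions}
The following hold:
\begin{enumerate}
\item\label{Adm:1} There exists an admissible function;
\item\label{Adm:2} If $\nu$ is admissible, then $\md\cX/\Ker\nu$ is an extension of $\cA$ in which $K_1$ and $K_2$ have a common complement;
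\item\label{Adm:3} For each $F\in\md\cX$ there is $N\geq 1$ such that $\nu(F)\leq Nu$ for all admissible $\nu$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\delta(T_i,0)=\delta(T_i,k)=0$, so $T_i$ is determined and $d(T_i)=0$. Also $d(\Gamma)=\mu(B/K_i)$. Hence the function in Theorem \ref{Extension theorem} vanishes on (N1), (N2) and (N3), which proves \eqref{Adm:1}.

Let $\nu$ be admissible. The functor $\cA\to\md\cX/\Ker\nu$ is exact by (N1). By \eqref{T sequence}, (N2) and (N3), the composite $h_\Gamma\to h_B\to h_{B/K_i}$ becomes invertible for $i=1,2$. Thus $h_\Gamma$ becomes a common complement, which proves \eqref{Adm:2}.

For \eqref{Adm:3}, write $F$ as a quotient of $h_P$ with $P=(Y,E,y)$. The kernel $(0,E,0)$ of $P\to Y$ is a subobject of $T_1\otimes E$. Hence $\nu(F)\leq\nu(h_P)\leq\mu(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Completion}]
Well-order the set consisting of all pairs of subobjects as in (C1) and all non-zero elements of $G^+$. Treat its members one after another, using Lemma \ref{Admissible functions} for a pair, adding a value for an element of $G^+$, and taking direct limits at limit ordinals. This gives an extension in which all instances of (C1) and (C2) coming from $(\cA,G,\mu)$ hold. Repeat the process countably many times and take the direct limit.
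\end{proof}

\begin{proof}[Proof of Theorem \ref{Main theorem} \eqref{Main:1}]
Apply Theorem \ref{Completion} to the zero category measured in $G$, and use Proposition \ref{From categories to rings}.
\end{proof}

\section{Functors of large measure}\label{Section large}
The group in Theorem \ref{Extension theorem} need not be simple when $G$ is. In this section we prepare to correct this, by showing that any one functor outside $\cN$ can be given large measure. We keep the notation $\cA,G,\mu,B,K_i,t,\cX,\cN$ of Section \ref{Section complements}.

\begin{Theorem}\label{Large measure}
Assume that $G$ is simple, and that $k$ is finite or $G$ has radius at most $r$ for some $r$. Let $F\in\md\cX$ with $F\notin\cN$. Then there is an admissible function $\nu$ such that $\nu(F)$ is an order-unit.
\end{Theorem}

The first lemma provides a sufficiently small order-unit.

\begin{Lemma}\label{Small unit}
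Let $G$ and $k$ be as in Theorem \ref{Large measure}. Let $V_1,\dots,V_l$ be finite-dimensional subspaces of morphism spaces of $\cA$, not all zero, and let $n\geq 1$. Then there are an embedding $G\subseteq G'$ and an order-unit $\varepsilon\in G'$ such that $n\varepsilon\leq\mu(\im\varphi)$ for all non-zero $\varphi\in V_1\cup\dots\cup V_l$.
\end{Lemma}

\begin{proof}
Let $\Sigma$ be the set of these elements $\mu(\im\varphi)$. It is non-empty and consists of order-units. We claim that there is $p\geq1$ such that each sum of $p$ elements of $\Sigma$, with repetitions allowed, is $\geq u$. If $k$ is finite, then $\Sigma$ is finite and the claim follows from the pigeonhole principle.

Otherwise let $s$ be a state as in the definition of radius. Any $p$ with $p\cdot\inf s(\Sigma)>r+1$ will do, so it suffices to show that $\inf s(\Sigma)>0$. Fix $V=V_j$, and for $\alpha>0$ let $V^\alpha$ be the span of all $\varphi\in V$ with $s\mu(\im\varphi)<\alpha$. Since $V$ is finite-dimensional, $V^\alpha$ equals one subspace $V^0$ for all small $\alpha$. The image of a sum lies in the sum of the images, so each $\varphi\in V^0$ satisfies $s\mu(\im\varphi)\leq\alpha\dim V$ for all small $\alpha$. As $s$ is positive on order-units, we get $V^0=0$. The claim follows.

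Now let $\Pi=G\oplus\bZ\varepsilon$, and let $C$ be the submonoid generated by $G^+$, by $\varepsilon$, by $pn\varepsilon-u$, and by all $m-n\varepsilon$ with $m\in\Sigma$. If $g\in G\cap C$, then
\[
g=g_0+i\varepsilon+j(pn\varepsilon-u)+(m_1-n\varepsilon)+\dots+(m_q-n\varepsilon)
\]
with $g_0\in G^+$, with $i,j,q\geq0$ and with $m_1,\dots,m_q\in\Sigma$. The coefficient of $\varepsilon$ vanishes, so $q\geq jp$. Hence $m_1+\dots+m_q\geq ju$, and $g\geq0$. In $G'=\Pi_C$ we have $0\leq\varepsilon\leq m$ for $m\in\Sigma$, and $u\leq pn\varepsilon$. Thus $u$ and $\varepsilon$ are order-units of $G'$.
\end{proof}

The second lemma provides a subobject on which linearly independent morphisms have independent images. It holds in any measured category.

\begin{Lemma}\label{Generic subobject}
Let $Y$ be an object of a measured category, and let $V_j\subseteq\Hom(Y,Q_j)$ be finitely many subspaces of dimension at most $n$, not all zero. Let $\varepsilon\geq 0$ satisfy $n\varepsilon\leq\mu(\im\varphi)$ for all $j$ and all non-zero $\varphi\in V_j$. Then in some extension there is a morphism $\eta\colon Z\to Y$ with $\mu(Z)=\varepsilon$ such that all the composites
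\[
Z\otimes V_j\xrightarrow{\eta\otimes1}Y\otimes V_j\xrightarrow{\operatorname{ev}}Q_j
\]
are monomorphisms.
\end{Lemma}

\begin{proof}
Since some $V_j$ is non-zero, we have $\varepsilon\leq\mu(Y)$. Apply Theorem \ref{Extension theorem} to $\cX(Y)$, with $\mu(Y)-\varepsilon$ in the role of $t$. Put $Z=h_\Gamma$, and let $\eta$ be induced by $\gamma$. Then $Z$ has measure $\varepsilon$ by \eqref{Basic values}. The kernel of the displayed composite is $h_P$, where $P=(\Ker\operatorname{ev},V_j,\text{inclusion})$. For a subspace $e\subseteq V_j$ the object $P(e)$ is the kernel of $Y\otimes e\to Q_j$, and therefore
\[
\delta(P,e)=(\dim e)\varepsilon-\mu(\im(Y\otimes e\to Q_j)).
\]
This is $0$ if $e=0$, and it is $\leq0$ otherwise by the assumption on $\varepsilon$. Hence $P$ is determined with $d(P)=0$, so $h_P$ vanishes in the extension.
\end{proof}

We now prove the theorem. We take a vector and a linear form witnessing that $F\notin\cN$, imitate them by a small subobject and a small quotient, and then choose a common complement compatible with both.

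\begin{proof}[Proof of Theorem \ref{Large measure}]
Write $F=\Coker(h_{P_1}\to h_{P_0})$ with $P_j=(Y_j,E_j,y_j)$, and let $f\colon Y_1\to Y_0$ be the first component of $P_1\to P_0$. Let $Q_0$ be the pushout of $f$ and $y_1$ in $\cA$. It comes with morphisms $c_0\colon Y_0\to Q_0$ and $\beta\colon B\otimes E_1\to Q_0$ satisfying
\begin{equation}\label{Pushout}
c_0f=\beta y_1.
\end{equation}
Let $H_0\subseteq\cA(Y_0,B)$ be the span of the components of $y_0$, and let $H_0'\subseteq\cA(B,Q_0)$ be the span of the components of $\beta$.

\emph{Step 1: A witness.} By Lemma \ref{Vector space model} there is an exact functor $M\colon\md\cX\to\Md k$ vanishing on $\cN$ with $M(F)\neq0$. We write $M(P)$ for $M(h_P)$, and we denote a morphism and its image under $M$ by the same letter. As in Lemma \ref{Admissible functions}, the restriction of $M$ to $\cA$ is exact, and $\gamma$ identifies $M(\Gamma)$ with a common complement $D_M$ of $M(K_1)$ and $M(K_2)$ in $M(B)$. By \eqref{Pullback} we have $M(P_j)=y_j^{-1}(D_M\otimes E_j)\subseteq M(Y_j)$.

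Choose $v\in M(P_0)$ outside $f(M(P_1))$. If $c_0v=\beta w$ with $w\in D_M\otimes E_1$, then, since $M$ preserves the pushout, there is $v_1\in M(Y_1)$ with $fv_1=v$ and $y_1v_1=w$. This contradicts the choice of $v$. Hence there is a linear form $\lambda$ on $M(Q_0)$ which vanishes on $\beta(D_M\otimes E_1)$ but not on $c_0v$. In summary,
\begin{equation}\label{Witness}
av\in D_M\ \text{ for }a\in H_0,\qquad \lambda(bD_M)=0\ \text{ for }b\in H_0',\qquad \lambda(c_0v)\neq0.
\end{equation}

Let $Y\subseteq Y_0$ be the intersection of the kernels of all $a\in H_0$ with $av=0$. Let $Q$ be the quotient of $Q_0$ by the sum of the images of all $b\in H_0'$ with $\lambda b=0$. It suffices to let $a$ and $b$ run through finite bases, so $Y$ and $Q$ exist, $v$ lies in $M(Y)$, and $\lambda$ factors through $M(Q)$. Let $H\subseteq\cA(Y,B)$ and $H'\subseteq\cA(B,Q)$ be the images of $H_0$ and $H_0'$, and let $c\colon Y_0\to Q$ be induced by $c_0$. Let $L_0\subseteq\cA(Y,Q)$ be the span of all $ba$ with $a\in H$ and $b\in H'$, and put $L=L_0+k\cdot c|_Y$. For $i=1,2$ the following hold:
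\begin{enumerate}[label=(\roman*)]
\item The map $H\to\cA(Y,B/K_i)$ is injective;
\item The map $H'\to\cA(K_i,Q)$ is injective;
\item $c|_Y\notin L_0$.
\end{enumerate}
Indeed, if $a\in H$ factors through $K_i$, then $av\in D_M\cap M(K_i)=0$, so $a=0$ by the definition of $Y$. If $b\in H'$ vanishes on $K_i$, then $\lambda b$ vanishes on $M(K_i)+D_M=M(B)$, so $b=0$ by the definition of $Q$. Finally, $\lambda(L_0v)=0$ and $\lambda(cv)\neq 0$ by \eqref{Witness}.

\emph{Step 2: A small subobject.} Choose $n$ larger than the dimensions of $H$, $H'$ and $L$. Apply Lemma \ref{Small unit}, with $n^2$ in place of $n$, to $L$ and the four images in (i) and (ii). After enlarging $G$ we get an order-unit $\varepsilon$ such that each non-zero morphism in these five spaces has image of measure at least $n^2\varepsilon$. By (i) and Lemma \ref{Generic subobject}, in some extension there is $\eta\colon Z\to Y$ with $\mu(Z)=n\varepsilon$ such that the induced morphisms
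\begin{equation}\label{Monos}
Z\otimes H\to B/K_i\quad(i=1,2)\qquad\text{and}\qquad Z\otimes L\to Q
\end{equation}
are monomorphisms.

\emph{Step 3: A small quotient.} Let $\pi\colon Q\to\overline Q$ be the cokernel of $Z\otimes L_0\to Q$. By (iii) and \eqref{Monos} the morphism $\pi c\eta\colon Z\to\overline Q$ is a monomorphism, so its image has measure $n\varepsilon$. We have $\mu(\Ker\pi)\leq(n-1)n\varepsilon$. Hence for $0\neq b\in H'$ the image of $\pi b|_{K_i}$ has measure at least $n^2\varepsilon-(n-1)n\varepsilon=n\varepsilon$. In particular, $b\mapsto \pi b|_{K_i}$ is injective on $H'$. Let $b_1,\dots,b_q$ be a basis of $H'$. By the dual of Lemma \ref{Generic subobject}, in a further extension there is $\zeta\colon\overline Q\to Z'$ with $\mu(Z')=\varepsilon$ such that
\begin{equation}\label{Epis}
(\zeta\pi b_j|_{K_i})_j\colon K_i\to Z'^{\,q}\quad(i=1,2)\qquad\text{and}\qquad \zeta\pi c\eta\colon Z\to Z'
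\end{equation}
are epimorphisms. By Theorem \ref{Completion} we may assume that this extension $\cB$ satisfies (C1).

\emph{Step 4: The complement.} In $\cB$, let $D_0\subseteq B$ be the image of $Z\otimes H\to B$, and let $D_1$ be the kernel of $(\zeta\pi b_j)_j\colon B\to Z'^{\,q}$. Then $D_0\subseteq D_1$ by the definition of $\pi$. By \eqref{Monos} and \eqref{Epis} we have
\[
D_0\cap K_i=0,\qquad D_1+K_i=B,\qquad \mu(D_1\cap K_i)=t-q\varepsilon.
\]
Thus $D_1\cap K_1$ and $D_1\cap K_2$ embed in $D_1/D_0$ as subobjects of equal measure. By (C1) they have a common complement $D/D_0$ there. Then $D\cap K_i\subseteq D_0\cap K_i=0$ and $D+K_i=D_1+K_i=B$. So $D$ is a common complement of $K_1$ and $K_2$ with $D_0\subseteq D\subseteq D_1$.

\emph{Step 5: Evaluation.} The functor $\cX\to\cB$ which sends $(Y',E,y)$ to
\[
y^{-1}(D\otimes E)=\Ker(Y'\to(B/D)\otimes E)
\]
is left exact. By Lemma \ref{Functor facts} \eqref{Functor:2} it extends to an exact functor $\Psi\colon\md\cX\to\cB$. It sends $h_A$ to $A$, $h_\Gamma$ to $D$, and $h_{T_i}$ to $D\cap K_i$. Hence it kills the generators of $\cN$, and $\nu=\mu\circ\Psi$ is admissible.

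Since $D_0\subseteq D$, the morphism $\eta$ factors through $\Psi(h_{P_0})\subseteq Y_0$. By \eqref{Epis} the restriction of $\zeta\pi c$ to $\Psi(h_{P_0})$ is therefore an epimorphism onto $Z'$. It vanishes on the image of $\Psi(h_{P_1})$, by \eqref{Pushout} and since $D\subseteq D_1$. Thus $Z'$ is a quotient of $\Psi(F)$. It follows that $\nu(F)\geq\varepsilon$, so $\nu(F)$ is an order-unit.
\end{proof}

\section{Simple unit-regular rings}
In this section we finish the proof of Theorem \ref{Main theorem}. We need to average the countably many admissible functions given by Theorem \ref{Large measure}. Dividing by an integer could destroy the perforation, so the weights will instead be encoded in the positive cone.

\begin{Proposition}\label{Simple step}
Let $(\cA,G,\mu)$ be a measured category where $k$, $\cA$ and $G$ are countable and $G$ is simple. Assume that $k$ is finite or that $G$ has radius at most $r$. Let $K_1,K_2\subseteq B$ be subobjects of equal measure. Then they have a common complement in an extension $(\cA',G',\mu')$ where $\cA'$ and $G'$ are countable and $G'$ is simple. If $G$ has radius at most $r$, then $G'$ can be chosen of radius at most $r$.
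\end{Proposition}

Note first that a state $s$ as in the definition of radius is the only state on $G$. Indeed, if $s(g)>m/n$ with $m\in \bZ$ and $n\geq 1$, then some positive multiple of $ng-mu$ lies in $G^+$. Hence each state $s_1$ satisfies $s_1(g)\geq m/n$. So $s_1(g)\geq s(g)$ for all $g$, which forces $s_1=s$.

\begin{proof}
We may assume $B\neq0$. Let $\cX$ and $\cN$ be as in Section \ref{Section complements}. The category $\md\cX$ is countable, and $h_B\notin\cN$ by Lemma \ref{Admissible functions} \eqref{Adm:1}. Let $F_1,F_2,\dots$ be a list, possibly with repetitions, of the objects outside $\cN$. For each $n\geq 1$ Theorem \ref{Large measure} gives an admissible function $\nu_n$, with values in an ordered group $G_n\supseteq G$, such that $\nu_n(F_n)$ is an order-unit.

Let $\Pi$ be the group of sequences $(x_n)\in\prod_{n\geq 1}G_n$ for which there is $N$ with $-Nu\leq x_n\leq Nu$ for all $n$. It contains $G$ as the constant sequences, and it contains $\nu(F)=(\nu_n(F))_n$ for all $F\in\md\cX$ by Lemma \ref{Admissible functions} \eqref{Adm:3}. Let $C\subseteq\Pi$ be the submonoid of those $(x_n)$ for which there is a bounded sequence of integers $(j_n)$ with
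\[
x_n\geq j_nu\ \text{ for all }n\qquad\text{and}\qquad\sum_{n\geq1}2^{-n}j_n=0.
\]
Such a sequence $(j_n)$ has a term $\geq0$. Since each $G\subseteq G_n$ is an embedding, it follows that $G\cap C=G^+$. Hence $G\to\Pi_C$ is an embedding of ordered groups, and $\nu$ is an admissible function with values in $\Pi_C$.

Fix $n$, and choose $N$ with $N\nu_n(F_n)\geq2^nu$. Taking $j_n=2^n-1$ and $j_m=-1$ for $m\neq n$ shows that $N\nu(F_n)-u\in C$. Thus $\nu(F)$ is an order-unit of $\Pi_C$ for every $F\notin\cN$.

Let $G'$ be the subgroup of $\Pi_C$ generated by $G$ and the values of $\nu$. It is countable. We order it by the cone consisting of $0$ and those elements of $G'$ which are order-units of $\Pi_C$. If $x$ is such an order-unit and $g\leq Nx$ in $\Pi_C$, then $(N+1)x-g$ is an order-unit of $\Pi_C$. Hence $G'$ is a simple ordered group. Since $G$ is simple, $G\to G'$ is an embedding. The function $\nu$ is admissible with values in $G'$, and $\Ker\nu=\cN$. By Lemma \ref{Admissible functions} \eqref{Adm:2} the countable category $\cA'=\md\cX/\cN$ is the required extension.

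Finally, assume $G$ has radius at most $r$, with state $s$. Every ordered group has a state by \cite[Corollary 4.4]{Goo86}, so choose a state $s'$ on $G'$. It restricts to $s$ by uniqueness, and it is positive on $G'^+\setminus\{0\}$. Enlarge $G'^+$ by adding all $g$ with $s'(g)>r$. The result is a submonoid on whose non-zero elements $s'$ is positive, and it makes $G'$ a simple ordered group of radius at most $r$. No new element of $G$ becomes positive, so we still have an extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main theorem} \eqref{Main:2} and \eqref{Main:3}]
Start with the zero category measured in $G$. Construct a sequence of extensions, each of which either adds a value or is given by Proposition \ref{Simple step}. All categories and groups in the sequence are countable, and all groups are simple. In case \eqref{Main:3} we keep the radius at most $r$. At each stage there are only countably many instances of (C1) and (C2), so we can arrange that each of them is treated at some later stage. The direct limit is then countable and satisfies (C1) and (C2), and its group is simple. In case \eqref{Main:3} the states are compatible by uniqueness, so this group has radius at most $r$, and hence a unique state. Now apply Proposition \ref{From categories to rings}.
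\end{proof}

\section{Failure of comparability}
In this section we apply Theorem \ref{Main theorem} to two explicit ordered groups. Over a regular ring a finitely generated submodule of a projective module is a direct summand \cite[Theorem 1.11]{Goo91}. So if $P$ and $P'$ are finitely generated projective and $P$ embeds in $P'$, then $[P]\leq[P']$. If the ring is unit-regular, then $[P]=[P']$ implies $P\cong P'$.

\begin{proof}[Proof of Corollary \ref{Main corollary}]
Let $G=\bZ$ with $G^+=\{ia+lb\mid i,l\geq0\}$ and $u=a+b$. Since $a$ and $b$ are coprime, $G^+$ contains all integers $\geq ab$. Hence $G$ is simple, and it has radius at most $ab/(a+b)$ with respect to the state $g\mapsto g/(a+b)$. Let $R$ be given by Theorem \ref{Main theorem} \eqref{Main:3}. The equality $[R]=a+b$ gives a decomposition $R=eR\oplus(1-e)R$ with $[eR]=a$ and $[(1-e)R]=b$. This proves \eqref{Cor:1}.

Assume $(eR)^j$ embeds in $((1-e)R)^j$ with $1\leq j<a$. Since $G\to K_0(R)$ is an embedding, we get $j(b-a)=ia+lb$ with $i,l\geq0$. Then $(j-l)b=(i+j)a>0$, so $a$ divides $j-l$, although $0<j-l<a$. This contradiction proves \eqref{Cor:2}.

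For $j=1$ the same computation shows that $g=b-a$ is not $\geq 0$ in $K_0(R)$, whereas $ag>0$. So $K_0(R)$ is not strictly unperforated. For a simple conical refinement monoid, such as $K_0(R)^+$, weak comparability is equivalent to strict unperforation by \cite[Section 3]{OPR11}. This proves \eqref{Cor:3}.
\end{proof}

Perforation also affects infinitely generated projective modules.

\begin{Corollary}\label{Free square}
Over any field $k$ there are a unit-regular algebra $R$ and a countably generated projective module $P$ such that $P\oplus P\cong R^{(\bN)}$, although $P$ has no submodule isomorphic to $R$.
\end{Corollary}

\begin{proof}
Let $G$ be the abelian group with generators $v_1,v_2,\dots$ and relations $2v_i=2v_j$. Let $G^+$ be the submonoid generated by the $v_i$, and put $u=2v_1$. There is a homomorphism $\deg\colon G\to\bZ$ with $\deg v_i=1$, so $G$ is an ordered group. Let $R$ be given by Theorem \ref{Main theorem} \eqref{Main:1}. Choose finitely generated projective modules $P_i$ with $[P_i]=v_i$, and put $P=\bigoplus_{i\geq 1}P_i$. Since $P_i\oplus P_i\cong R$, we have $P\oplus P\cong R^{(\bN)}$.

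If $R$ embeds in $P$, then it embeds in $P_1\oplus\dots\oplus P_n$ for some $n$. Hence $v_1+\dots+v_n-u=\sum_ic_iv_i$ in $G$, with integers $c_i\geq0$. The coefficient of $v_i$ is well defined modulo $2$, so $c_1,\dots,c_n$ are odd. Applying $\deg$ gives $n-2\geq n$, which is absurd.
\end{proof}

\begin{Remark}\label{Limits}
The embedding in Theorem \ref{Main theorem} \eqref{Main:1} cannot in general be an isomorphism. The group $K_0(R)$ always has the interpolation property, and Wehrung \cite{Weh98b} constructed dimension groups of cardinality $\aleph_2$ which do not arise from regular rings. Our argument does not decide whether each countable interpolation group with order-unit is isomorphic to $K_0$ of a unit-regular ring. It also says nothing about the separativity problem for regular rings, for which see \cite{AGOPP24}, because the last step in the proof of Lemma \ref{Fixed point lemma} uses cancellation in $G$.
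\end{Remark}

\end{document}
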